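\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\haus}{\mathcal{H}}

\begin{document}

\title{Gromov's Isolation Theorem under Macroscopic Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^n,g)$ be a closed Riemannian manifold such that unit balls in the universal cover have volume at most $V$, and unit balls in $M$ have volume at most $\varepsilon(n,V)$. Then $M$ is a union of $n$ open sets whose components have virtually nilpotent image in $\pi_1(M)$. In particular its simplicial volume vanishes. Thus Gromov's isolation theorem holds with no pointwise curvature bound and no assumption on the fundamental group. We prove a scale invariant form of this result, which has a converse. When $M$ is aspherical with bounded diameter, we obtain an almost flat theorem and a finiteness theorem from the volume of a single ball in the universal cover.
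\end{abstract}

\maketitle

\section{Introduction}

Many basic results on collapsed manifolds assert that a curvature bound and a small volume together constrain the topology \cite{GromovAF,GromovVBC,Fukaya,KW,Zamora}. It is natural to ask how much of this survives when the curvature is controlled only on a macroscopic scale.

\bigskip

We consider closed Riemannian manifolds $(M^n,g)$, $n\ge2$, with universal cover $\tilde M$, such that
\begin{equation}\label{H}
\begin{split}
\Vol B_1(\tilde x)&\le V\quad\text{for all }\tilde x\in\tilde M\,,\\
\Vol B_1(x)&\le\varepsilon\quad\,\text{for all }x\in M\,.
\end{split}
\end{equation}
In the terminology of Guth \cite{GuthICM}, the first line is a lower bound on the \emph{macroscopic scalar curvature} at scale one. It follows from $\Ric\ge-(n-1)$, but it is far weaker. It gives no volume doubling and no Gromov--Hausdorff precompactness, and the Margulis lemma fails under it (see Section \ref{ss:margulis}).

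Assuming $\Ric\ge-(n-1)$, Gromov proved two theorems about the simplicial volume $\|M\|$ in \cite[Section 0.5]{GromovVBC}. The \emph{main inequality} states that $\|M\|\le C(n)\Vol(M)$. The \emph{isolation theorem} states that $\|M\|=0$ if all unit balls of $M$ have volume at most $\varepsilon(n)$.

The main inequality is known in the macroscopic setting, by work of Guth \cite{Guth} for hyperbolic manifolds and of Braun and Sauer \cite{BS} in general; see also \cite{BK,Alpert}. This does not imply an isolation theorem, even when the total volume is small, because nonzero simplicial volumes accumulate at zero in every dimension $n\ge4$ \cite{HL}. The closest result is due to Sabourau \cite{Sabourau}. He treats manifolds that carry a negatively curved metric, with a volume threshold depending on the manifold. To our knowledge the macroscopic isolation theorem has remained open in general, and our main result establishes it.

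We call an open set $U\subset M$ \emph{nil} if, for each component $U'$ of $U$, the image of $\pi_1(U')\to\pi_1(M)$ is virtually nilpotent.

\begin{theorem}\label{thm:isolation}
For every $n\ge2$ and $V>0$ there is $\varepsilon=\varepsilon(n,V)>0$ such that every closed manifold $(M^n,g)$ satisfying \eqref{H} is a union of $n$ nil open sets. In particular, $\|M\|=0$ if $M$ is oriented, and all the $L^2$-Betti numbers of $M$ vanish if $M$ is aspherical.
\end{theorem}

This is a consequence of a scale invariant inequality, which characterizes the manifolds that admit no such cover.

\begin{theorem}\label{thm:sharp}
There are constants $c(n,\delta)>0$, for $n\ge2$ and $\delta>0$, such that the following holds for every closed manifold $M^n$.
\begin{itemize}
\item[(i)] If $M$ is not a union of $n$ nil open sets, then for every metric on $M$ there is a point $x\in M$, with lift $\tilde x$, such that
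\begin{equation}\label{eq:main}
\left(\frac{\Vol B_R(\tilde x)}{R^n}\right)^{\delta}\,\frac{\Vol B_R(x)}{R^n}\ \ge\ c(n,\delta)\quad\text{for all }R>0,\ \delta>0\,.
\end{equation}
\item[(ii)] If $M$ is a union of $n$ nil open sets, then there are $\delta>0$ and metrics $g_t$ on $M$ such that
$\big(\sup_{\tilde x}\Vol_{g_t}B_1(\tilde x)\big)^\delta\,\Vol_{g_t}(M)\to0$ as $t\to0$.
\end{itemize}
\end{theorem}

We prove (i) for discrete groups of isometries that need not act freely. This yields a bound of Kazhdan--Margulis type.

\begin{corollary}\label{cor:index}
Let $(M^n,g)$ be closed and not a union of $n$ nil open sets, for instance with $\|M\|>0$. Assume that unit balls in $\tilde M$ have volume at most $V$. Then every discrete group $G\le\Isom(\tilde M)$ containing $\pi_1(M)$ satisfies
\[
[G:\pi_1(M)]\le c(n,\delta)^{-1}\,V^\delta\,\Vol(M)\quad\text{for all }\delta>0\,.
\]
\end{corollary}

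For a large class of aspherical manifolds, Farb and Weinberger \cite{FW} conjectured a bound on such indices that depends only on $\pi_1(M)$. Van Limbeek \cite{vL} obtained a bound in terms of the Ricci curvature, the diameter and the injectivity radius. Corollary \ref{cor:index} does not settle that conjecture. When $\|M\|>0$, it replaces these three quantities by two volumes.

\bigskip

The mechanism of the proof is taken from the work of Bru\`e, Naber and Semola \cite{BNS} on limits of tori. There the topology forces the universal cover to be noncollapsed, through the filling estimates of \cite{GromovFill}, and this is what brings the deck group under control. In \cite{BNS} the control is obtained from an equivariant limit, which requires a curvature bound. Our point is that topological noncollapsing can take the place of that bound. A lower volume bound upstairs at a small scale, combined with the first line of \eqref{H}, gives doubling at some intermediate scale. At that scale the short deck transformations form an approximate group, and the theorem of Breuillard, Green and Tao \cite{BGT} substitutes for the equivariant limit. All of this is needed at one point only.

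The individual tools are not new. Deducing nilpotency from a comparison of volumes goes back to Gromov's proof of the isolation theorem \cite[Section 3.4]{GromovVBC}. A Margulis lemma under a packing condition is proved in \cite{BGT}. We find the noncollapsed point by the separating sets of Papasoglu \cite{Papasoglu} and Nabutovsky \cite{Nabutovsky}, and we let the radius depend on the local fundamental group, as in \cite{Sabourau}. The metrics in Theorem \ref{thm:sharp}(ii) are of the kind used by Babenko and Sabourau \cite{BabS}.

\bigskip

For aspherical manifolds of bounded diameter, the cover is noncollapsed at every point, exactly as in \cite{BNS}, and more can be said. Recall that a subgroup $N\le\Gamma$ is \emph{commensurated} if $N\cap\gamma N\gamma^{-1}$ has finite index in $N$ for all $\gamma\in\Gamma$.

\begin{theorem}\label{thm:aspherical}
For every $n\ge2$ and $V>0$ there are $\varepsilon>0$ and a finite list of groups such that the following holds. Let $(M^n,g)$ be closed and aspherical, and let $\tilde x\in\tilde M$.
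\begin{itemize}
\item[(i)] If $\diam(M)\le\varepsilon$ and $\Vol B_1(\tilde x)\le V$, then $M$ is homeomorphic to an infranilmanifold.
\item[(ii)] If $\diam(M)\le1$ and $\Vol B_{10}(\tilde x)\le V$, then either $\pi_1(M)$ has an infinite, finitely generated, nilpotent, commensurated subgroup, or $\Vol(M)\ge\varepsilon$ and $\pi_1(M)$ belongs to the list.
\end{itemize}
In particular, the manifolds in (ii) with word hyperbolic fundamental group fall into finitely many homotopy types.
\end{theorem}

Under a lower Ricci bound, (i) is due to Kapovitch and Wilking \cite{KW}. Under the same bound, Zamora \cite{Zamora} showed that collapse produces a nontrivial \emph{normal} abelian subgroup, extending work of Fukaya \cite{Fukaya}. Finiteness theorems without curvature bounds were proved in \cite{BCGS}, with constants depending on a hyperbolicity constant. We do not know whether Zamora's conclusion holds in our generality.

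\begin{question}
Can ``commensurated'' be replaced by ``normal'' in Theorem \ref{thm:aspherical}(ii)?
\end{question}

\section{Preliminary Results}

Manifolds are connected and without boundary, and balls are open. We write $\haus^k$ for the Hausdorff measure defined by the sums $\sum(\diam E_i)^k$, with no normalizing factor. Thus $\haus^0$ is the counting measure. On an $n$-dimensional Riemannian manifold or orbifold we have $\Vol=2^{-n}\omega_n\haus^n$, where $\omega_n$ is the volume of the Euclidean unit ball.

\subsection{Aspherical Manifolds and Amenable Covers}

The following is the curvature-free form of the noncollapsing statement used in \cite{BNS}.

\begin{theorem}[\cite{Guth}]\label{thm:guth}
There is $c_n>0$ such that, for every closed aspherical $(M^n,g)$ and every $R>0$, some ball of radius $R$ in $\tilde M$ has volume at least $c_nR^n$.
\end{theorem}

Moving this ball by a deck transformation, we obtain
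\begin{equation}\label{eq:guth}
\Vol B_{2D}(\tilde x)\ge c_nD^n\quad\text{for all }\tilde x\in\tilde M\text{ and }D\ge\diam(M)\,.
\end{equation}

\begin{theorem}[\cite{GromovVBC,Sauer}]\label{thm:vanishing}
Let a closed manifold $M^n$ be covered, with multiplicity at most $n$, by connected open sets whose fundamental groups have amenable image in $\pi_1(M)$. If $M$ is oriented, then $\|M\|=0$. If $M$ is aspherical, then all its $L^2$-Betti numbers vanish.
\end{theorem}

\subsection{Approximate Groups}

We use the following part of \cite[Theorem 1.6]{BGT}. The subgroup produced there is finitely generated and finite-by-nilpotent, hence virtually nilpotent.

\begin{theorem}[\cite{BGT}]\label{thm:BGT}
For every $K\ge1$ there is an integer $m(K)\ge1$ with the following property. Let $A$ be a finite symmetric subset of a group, containing the identity, such that $A^2\subset FA$ for a set $F$ with $|F|\le K$. Then $A$ meets at most $m(K)$ left cosets of some finitely generated virtually nilpotent subgroup.
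\end{theorem}

Let $G$ be a discrete group of isometries of a complete Riemannian manifold $X$. For $x\in X$ and $r>0$ we set
\begin{equation}
A_r(x):=\{\gamma\in G:\dist(\gamma x,x)<2r\}\,,\qquad G_r(x):=\langle A_r(x)\rangle\,.
\end{equation}
The set $A_r(x)$ is finite and symmetric, and it consists of those $\gamma$ for which $\gamma B_r(x)$ meets $B_r(x)$. Also $A_r(x)^j\subset A_{jr}(x)$.

\begin{lemma}\label{lem:packing}
If $\Vol B_{5s}(x)\le K\Vol B_s(x)$, then $A_s(x)^2\subset FA_s(x)$ for some $F\subset G$ with $|F|\le K$.
\end{lemma}

\begin{proof}
Let $F\subset A_s(x)^2$ be maximal such that the balls $B_s(fx)$, $f\in F$, are pairwise disjoint. These balls lie in $B_{5s}(x)$ and all have the volume of $B_s(x)$, so $|F|\le K$. If $\gamma\in A_s(x)^2$, then by maximality $B_s(\gamma x)$ meets some $B_s(fx)$. This means that $f^{-1}\gamma\in A_s(x)$.
\end{proof}

\subsection{Separating Sets in Metric Spaces}

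Let $Y$ be a compact metric space, and write $\Sigma_s(y):=\{z\in Y:\dist(y,z)=s\}$. With our normalization, Eilenberg's inequality \cite[2.10.25]{Federer} reads
\begin{equation}\label{eq:eilenberg}
\int_{(0,r)}^{*}\haus^k\big(E\cap\Sigma_s(y)\big)\,ds\le\haus^{k+1}\big(E\cap B_r(y)\big)\quad\text{for all }E\subset Y\,.
\end{equation}
The next statement is a variable radius version of the argument in \cite{Papasoglu,Nabutovsky}; compare \cite{Sabourau}. We give the proof in the form that we need.

\begin{proposition}\label{prop:separating}
Let $Y$ be a compact metric space with $\haus^n(Y)<\infty$, and let $\rho:Y\to(0,\infty)$ be continuous. Call a subset of $Y$ \emph{small} if it lies in $B_{\rho(y)}(y)$ for some $y\in Y$. Then at least one of the following holds:
\begin{itemize}
\item[(a)] $Y$ is a union of $n$ open sets, each of which is a disjoint union of small open sets;
\item[(b)] there is $y\in Y$ such that $\haus^n(B_r(y))\ge r^n/n!$ for all $0<r\le\rho(y)$.
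\end{itemize}
\end{proposition}

\begin{proof}
Given closed sets $Z\subset W\subset Y$, we say that $Z$ \emph{separates} $W$ if $W\setminus Z$ is a disjoint union of small, relatively open sets.

If $\haus^{k+1}(W)<\infty$, then some separating set has finite $\haus^k$ measure. Indeed, by \eqref{eq:eilenberg} and compactness we can cover $Y$ by finitely many balls $B_{r_j}(y_j)$ with $r_j<\rho(y_j)$ and $\haus^k(W\cap\Sigma_{r_j}(y_j))<\infty$. Let $Z:=\bigcup_jW\cap\Sigma_{r_j}(y_j)$. Sorting the points of $W\setminus Z$ by the first ball that contains them shows that $Z$ separates $W$.

Fix $\eta>0$ and set $Z_n:=Y$. For $k=n-1,\dots,0$, choose a set $Z_k$ separating $Z_{k+1}$ whose $\haus^k$ measure is within $\eta$ of the infimum over all such sets. These measures are all finite.

Suppose first that $Z_0=\emptyset$. Then $Y$ is the union of the $n$ sets $Z_k\setminus Z_{k-1}$, $1\le k\le n$. Each of them is a disjoint union of small, relatively open sets $P_a$. The sets
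\[
\Big\{z\in Y:\dist(z,P_a)<\dist\Big(z,\bigcup_{b\ne a}P_b\Big)\Big\}
\]
are open and pairwise disjoint, and each contains the corresponding $P_a$. Intersecting each with a ball $B_{\rho(y)}(y)$ that contains $P_a$, we obtain (a).

Suppose now that $y\in Z_0$, and put $\mu_k(r):=\haus^k(Z_k\cap B_r(y))$. For $s<\rho(y)$, the closed set
\[
Z':=\big(Z_k\setminus B_s(y)\big)\cup\big(Z_{k+1}\cap\Sigma_s(y)\big)
\]
separates $Z_{k+1}$. This is because $Z_{k+1}\setminus Z'$ is the disjoint union of the small set $Z_{k+1}\cap B_s(y)$ and of the part of $Z_{k+1}\setminus Z_k$ at distance greater than $s$ from $y$. The choice of $Z_k$ therefore gives
\[
\mu_k(s)\le\haus^k\big(Z_{k+1}\cap\Sigma_s(y)\big)+\eta\,.
\]
Integrating and using \eqref{eq:eilenberg}, we find
\[
\mu_{k+1}(r)\ge\int_0^r\mu_k(s)\,ds-\eta r\quad\text{for }0<r\le\rho(y)\,.
\]
Since $\mu_0\ge1$, induction gives $\haus^n(B_r(y))\ge r^n/n!-C\eta$, where $C$ depends only on $n$ and $\max\rho$.

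If (a) fails, we thus obtain such a point $y_j$ for each $\eta=1/j$. We may assume that $y_j\to y$. If $r'<r\le\rho(y)$, then for large $j$ we have $r'<\rho(y_j)$ and $B_{r'}(y_j)\subset B_r(y)$. Letting $j\to\infty$ and then $r'\to r$ proves (b).
\end{proof}

\section{Proof of the main result}

Theorems \ref{thm:isolation} and \ref{thm:sharp}(i), as well as Corollary \ref{cor:index}, will follow from an equivariant statement.

\begin{theorem}\label{thm:equivariant}
There are constants $c(n,\delta)>0$ such that the following holds. Let $G$ be a discrete group of isometries of a complete Riemannian manifold $X^n$, with compact quotient $Y=X/G$. Then at least one of the following holds:
\begin{itemize}
\item[(a)] $X$ is a union of $n$ open $G$-invariant sets, all of whose components have virtually nilpotent stabilizers;
\item[(b)] there is $x\in X$, with image $y\in Y$, such that
\[
\left(\frac{\Vol B_R(x)}{R^n}\right)^{\delta}\,\frac{\Vol B_R(y)}{R^n}\ \ge\ c(n,\delta)\quad\text{for all }R>0,\ \delta>0\,.
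\]
\end{itemize}
\end{theorem}

We assume that (a) fails. In particular $G$ is not virtually nilpotent. The argument has four steps.
\begin{itemize}
\item[(1)] We define the largest scale $\rho(x)$ at which the short elements of $G$ generate a virtually nilpotent group.
\item[(2)] We use the failure of (a) to find a point at which both $Y$ and $X$ are noncollapsed up to the scale $\rho$.
\item[(3)] We show that above the scale $\rho$ the volume in $X$ grows faster than any power of the radius, at a universal rate.
\item[(4)] We combine the two estimates.
\end{itemize}

\subsection{Step 1}
Set
\begin{equation}
\rho(x):=\sup\{r>0:G_r(x)\text{ is virtually nilpotent}\}\,.
\end{equation}
For small $r$ the group $G_r(x)$ is the finite stabilizer of $x$, and for $r>\diam(Y)$ it is all of $G$. Hence $0<\rho(x)<\infty$. The set $A_{\rho(x)}(x)$ is finite and defined by a strict inequality, so it equals $A_r(x)$ for some $r<\rho(x)$. Thus $G_{\rho(x)}(x)$ is itself virtually nilpotent.

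The function $\rho$ is $G$-invariant. It is $1$-Lipschitz, since $A_r(x')\subset A_{r+\dist(x,x')}(x)$. We regard it as a continuous function on $Y$.

\medskip

\textbf{Claim 1.1:} Let $x\in X$ have image $y$. Every connected subset $C$ of the preimage of $B_{\rho(y)}(y)$ has virtually nilpotent stabilizer in $G$.

\medskip

Write $B:=B_{\rho(x)}(x)$ and $H:=G_{\rho(x)}(x)$. The preimage of $B_{\rho(y)}(y)$ is the union of the open sets $\gamma HB$, for $\gamma H\in G/H$. These are pairwise disjoint, since $\gamma B\cap\gamma'B\ne\emptyset$ implies $\gamma^{-1}\gamma'\in H$. Hence $C$ lies in a single set $\gamma HB$, and its stabilizer is contained in $\gamma H\gamma^{-1}$. \qed

\subsection{Step 2}
Apply Proposition \ref{prop:separating} to $Y$ and $\rho$. If its first alternative held, then by Claim 1.1 the preimages of the $n$ open sets would satisfy (a) of Theorem \ref{thm:equivariant}. So the second alternative holds at some point $y\in Y$.

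Let $x$ be a lift of $y$, and write $\rho:=\rho(x)$ from now on. The projection is $1$-Lipschitz and maps $B_r(x)$ onto $B_r(y)$. Therefore
\begin{equation}\label{eq:noncollapsed}
\Vol B_r(x)\ge\Vol B_r(y)\ge b\,r^n\quad\text{for }0<r\le\rho\,,\qquad b:=\frac{\omega_n}{2^n\,n!}\,.
\end{equation}

\subsection{Step 3}
The next claim holds at every point of $X$, and for every discrete group of isometries.

\medskip

\textbf{Claim 3.1:} For every integer $d\ge1$ there is $a(d)\in(0,1]$ with the following property. If $G_r(x)$ is not virtually nilpotent, then
\begin{equation}\label{eq:growth}
\Vol B_R(x)\ge a(d)\left(\frac Rr\right)^d\Vol B_r(x)\quad\text{for all }R\ge r\,.
\end{equation}

Let $K:=5^d$, and let $m:=m(K)$ be given by Theorem \ref{thm:BGT}. We first show that
\begin{equation}\label{eq:nodoubling}
\Vol B_{5s}(x)>K\Vol B_s(x)\quad\text{for all }s\ge mr\,.
\end{equation}
Suppose that this fails for some $s\ge mr$. By Lemma \ref{lem:packing} and Theorem \ref{thm:BGT}, the set $A_s(x)$ meets at most $m$ left cosets of a virtually nilpotent subgroup $N\le G$. Put $S:=A_r(x)$, so that $S^m\subset A_s(x)$. In the chain
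\[
N\subset SN\subset S^2N\subset\dots\subset S^mN
\]
each term is a union of at most $m$ left cosets of $N$. Hence $S^{j+1}N=S^jN$ for some $j<m$, and so $G_r(x)N=S^jN$. It follows that $G_r(x)\cap N$ has index at most $m$ in $G_r(x)$. This contradicts the hypothesis, and \eqref{eq:nodoubling} is proved.

If $R\ge mr$, choose $j\ge0$ with $5^jmr\le R<5^{j+1}mr$. Iterating \eqref{eq:nodoubling} gives
\[
\Vol B_R(x)\ge5^{dj}\Vol B_{mr}(x)\ge\left(\frac{R}{5mr}\right)^d\Vol B_r(x)\,.
\]
For $r\le R<mr$, the inequality between the outer terms is trivial. So we may take $a(d):=(5m)^{-d}$. \qed

\subsection{Step 4}
Let $x$ and $y$ be the points found in Step 2. Given $\delta>0$, fix an integer $d$ with $\delta(d-n)\ge n$.

If $R\le\rho$, then by \eqref{eq:noncollapsed} the product in (b) is at least $b^{1+\delta}$.

If $R>\rho$, then Claim 3.1 applies to every $r\in(\rho,R]$. Letting $r\to\rho$ and using \eqref{eq:noncollapsed}, we get
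\[
\frac{\Vol B_R(x)}{R^n}\ge a(d)\,b\left(\frac R\rho\right)^{d-n},\qquad\frac{\Vol B_R(y)}{R^n}\ge b\left(\frac R\rho\right)^{-n}.
\]
By the choice of $d$, the product in (b) is then at least $c(n,\delta):=a(d)^\delta b^{1+\delta}$. This completes the proof of Theorem \ref{thm:equivariant}. \qed

\subsection{Proofs of Theorem \ref{thm:isolation}, Theorem \ref{thm:sharp}(i) and Corollary \ref{cor:index}}

Let $X=\tilde M$, and let $G\le\Isom(\tilde M)$ be a discrete group containing $\Gamma:=\pi_1(M)$. Suppose that alternative (a) of Theorem \ref{thm:equivariant} holds. Then the $n$ sets descend to open sets covering $M$. For a component $U'$ of one of them, the image of $\pi_1(U')$ in $\Gamma$ is the $\Gamma$-stabilizer of a component of the preimage of $U'$. So these $n$ open sets are nil.

Consequently, if $M$ is not a union of $n$ nil open sets, then alternative (b) holds for $G$. For $G=\Gamma$, this is Theorem \ref{thm:sharp}(i).

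If \eqref{H} holds with $\varepsilon<c(n,1)/V$, then \eqref{eq:main} fails at every point for $R=\delta=1$. So $M$ is a union of $n$ nil open sets. Their components form a cover to which Theorem \ref{thm:vanishing} applies, and Theorem \ref{thm:isolation} follows.

For general $G$, the points of $\tilde M$ with nontrivial stabilizer form a locally finite union of proper totally geodesic submanifolds, which is a null set. Hence $\Vol(\tilde M/G)=\Vol(M)/[G:\Gamma]$. Alternative (b) with $R=1$ gives $V^\delta\Vol(\tilde M/G)\ge c(n,\delta)$, which is Corollary \ref{cor:index}. \qed

\subsection{Proof of Theorem \ref{thm:aspherical}}

We apply the notation of Section 2 to the action of $\Gamma:=\pi_1(M)$ on $\tilde M$. The group $\Gamma$ is torsion free and has cohomological dimension $n$.

\medskip

(i) Assume that $D:=\diam(M)\le1/2$ and that $\Gamma=G_{2D}(\tilde x)$ is not virtually nilpotent. Claim 3.1, with $d=n+1$, $r=2D$ and $R=1$, together with \eqref{eq:guth} gives
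\[
V\ge a(n+1)\,(2D)^{-n-1}\,c_nD^n\,.
\]
This bounds $D$ from below in terms of $n$ and $V$. So if $\varepsilon$ is small, then $\Gamma$ is virtually nilpotent.

A finitely generated, torsion free, virtually nilpotent group is the fundamental group of an infranilmanifold \cite{LR}. Thus $M$ is homotopy equivalent to an infranilmanifold. It is then homeomorphic to it, by \cite{FH} for $n\ge5$, by \cite{FQ} for $n=4$, by geometrization for $n=3$, and by the classification of surfaces for $n=2$.

\medskip

(ii) By \eqref{eq:guth} we have $\Vol B_2(\tilde x)\ge c_n$. So Lemma \ref{lem:packing} applies with $s=2$ and $K:=V/c_n$. The set $A:=A_2(\tilde x)$ generates $\Gamma$, and $A^2\subset FA$ with $|F|\le K$.

For a subgroup $N\le\Gamma$, let $\nu(N)$ be the number of left cosets of $N$ that meet $A$. If $\gamma\in A$, then $\gamma^{-1}A\gamma\subset A^3\subset F^2A$. Hence $\nu(\gamma N\gamma^{-1})\le K^2\nu(N)$. A coset of an intersection of two subgroups is determined by the two cosets that contain it, so
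\begin{equation}\label{eq:cosets}
\nu(N\cap\gamma N\gamma^{-1})\le K^2\,\nu(N)^2\quad\text{for all }\gamma\in A\,.
\end{equation}

Theorem \ref{thm:BGT} provides a finitely generated virtually nilpotent subgroup $N\le\Gamma$ with $\nu(N)\le m(K)$. Its Hirsch length equals its cohomological dimension, so it is at most $n$. If $N\cap\gamma N\gamma^{-1}$ has smaller Hirsch length than $N$ for some $\gamma\in A$, we replace $N$ by this intersection.

After at most $n$ replacements we reach a subgroup $N$ such that $N\cap\gamma N\gamma^{-1}$ has the same Hirsch length as $N$ for every $\gamma\in A$. This intersection then has finite index in both $N$ and $\gamma N\gamma^{-1}$. The commensurator of $N$ is therefore a subgroup containing $A$, so $N$ is commensurated in $\Gamma$. Moreover, \eqref{eq:cosets} gives $\nu(N)\le C=C(n,V)$.

If $N$ is infinite, then a nilpotent subgroup of finite index in $N$ gives the first alternative.

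Otherwise $N$ is trivial, and $|A|\le C$. The projection $B_2(\tilde x)\to M$ is at most $|A|$-to-one, so $\Vol(M)\ge c_n/C$. The translates of the connected open set $B_2(\tilde x)$ cover the simply connected space $\tilde M$. By \cite[Theorem I.8.10]{BH}, the group $\Gamma$ has a presentation with generating set $A$ and relators of length three. There are only finitely many groups with such a presentation on at most $C$ generators.

Finally, let $\Gamma$ be word hyperbolic. It is not virtually cyclic, since $n\ge2$. Every infinite nilpotent subgroup of $\Gamma$ is cyclic and has virtually cyclic commensurator. So the first alternative cannot occur. The last assertion follows, because $\Gamma$ determines the homotopy type of $M$. \qed

\subsection{Sharpness}

\subsubsection{Collapsing along a nil cover}
We prove Theorem \ref{thm:sharp}(ii). Let $U_1,\dots,U_n$ be nil open sets covering $M$. Fix a metric $g$ and a smooth partition of unity $\varphi_1,\dots,\varphi_n$ with $\operatorname{supp}\varphi_j\subset U_j$. For $0<t\le1$, set
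\begin{equation}
g_t:=t^2g+4n^2\sum_{j=1}^nd\varphi_j\otimes d\varphi_j\,.
\end{equation}
Below, $C$ denotes constants independent of $t$. Since $\sum_jd\varphi_j=0$, the second term has rank at most $n-1$. Hence $d\Vol_{g_t}\le Ct\,d\Vol_g$, and in particular $\Vol_{g_t}(M)\le Ct$.

Given $\tilde x\in\tilde M$, choose $j$ with $\varphi_j\ge1/n$ at the image of $\tilde x$. Along a path from $\tilde x$ of $g_t$-length less than $1$, the function $\varphi_j$ changes by less than $1/(2n)$. Such a path therefore stays over the compact set $Q_j:=\{\varphi_j\ge1/(2n)\}\subset U_j$. Its $g$-length is less than $1/t$.

The set $Q_j$ meets only finitely many components $U'$ of $U_j$. For each of them, fix a component $\tilde U'$ of its preimage, with virtually nilpotent stabilizer $N$. The part of $\tilde U'$ lying over $Q_j$ has the form $NQ$ for a compact set $Q$. After applying a deck transformation, we may assume that $\tilde x$ lies in one of these finitely many sets $Q$. The paths above then stay in $NQ$.

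The set $S:=\{\gamma\in N:\dist_g(\gamma Q,Q)\le1\}$ is finite. Cutting a path into pieces of $g$-length at most $1$, we see that the $g_t$-ball $B_1(\tilde x)$ lies in $S^{\lceil1/t\rceil}Q$. Finitely generated virtually nilpotent groups have polynomial growth \cite{Wolf}. So there is $d\ge1$, independent of $\tilde x$ and $t$, such that
\[
\Vol_{g_t}B_1(\tilde x)\le Ct^{-d}\,.
\]
The product in Theorem \ref{thm:sharp}(ii) is thus at most $Ct^{1-\delta d}$, which tends to zero for $\delta<1/d$. \qed

\subsubsection{Failure of the Margulis lemma}\label{ss:margulis}
Theorem \ref{thm:isolation} cannot be proved by bounding $\rho$ from below at every point. To see this, take a figure eight in $\mathbb R^{n+1}$ whose two loops have a very small length $\ell$, with $n\ge3$. Let $M$ be the smoothed boundary of its $\tau$-neighborhood. For fixed $\ell$, the unit balls of $\tilde M$ have volume tending to zero as $\tau\to0$, so \eqref{H} holds for small $\tau$. Nevertheless, two loops of length about $\ell$ generate a free group of rank two. This is why Step 2 is needed: it selects a point at which the cover is noncollapsed.

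\end{document}
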